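\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\para#1{\vskip .4\baselineskip\noindent{\bf #1}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\tp}{{\rm T}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title{Invariance principle for a passive tracer driven by a Gaussian incompressible flow with long memory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a particle carried, without molecular diffusion, by a stationary divergence-free Gaussian velocity field. We prove that under diffusive scaling it converges to a nondegenerate Brownian motion. Neither the Markov property nor mixing in time is assumed. The spectral measure has to dominate an arbitrarily small nondeterministic component and to satisfy an infrared condition, which is optimal up to a logarithmic factor. The proof writes the field as a mixed noise, made of a part with memory, which is frozen, and a part which is renewed independently on each block of time.
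\end{abstract}

\section{Introduction}
On a probability space $(\Omega,\mathcal F,P)$ with expectation $\E$, consider a centered Gaussian field $V:\R\times\R^d\to\R^d$, $d\ge2$, which is divergence free and stationary in time and space. Its law is described by a measure $S$ with values in the nonnegative Hermitian matrices:
\[
\E[V(t,x)V(0,0)^\tp]=\int_{\R\times\R^d}e^{\ii(\omega t+k\cdot x)}S(\dd\omega,\dd k).
\]
We put $\mu={\rm tr}\,S$ and measure frequencies by the parabolic norm $\varrho(\omega,k)=\max\{|\omega|^{1/2},|k|\}$. The norm of $L^p(P)$ is written $\|\cdot\|_p$.

The motion of a passive tracer is given by
\begin{equation}\label{ode}
\dot X_t=V(t,X_t),\qquad X_0=0.
\end{equation}
A basic problem of turbulent transport, going back to Taylor \cite{Ta} and, for Gaussian fields, to Kraichnan \cite{Kr}, is to decide when $X$ behaves like a Brownian motion at large times. See \cite{KLO,MK} for surveys. A standard test case is the family
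\begin{equation}\label{power}
\E[V(t,x)V(0,0)^\tp]=\int_{\R^d}e^{\ii k\cdot x-|k|^{2\beta}|t|}\Big(I_d-\frac{kk^\tp}{|k|^2}\Big)\frac{\mathbf 1_{\{|k|\le1\}}}{|k|^{2\alpha+d-2}}\,\dd k,\qquad \alpha<1,\ \beta\ge0 .
\end{equation}

Much is known when a molecular diffusion, that is, an independent Brownian motion, is added to (\ref{ode}). Homogenization then holds if $V$ has a stationary stream matrix with enough moments (Landim, Olla and Yau \cite{LOY}, Fehrman \cite{Fe}). It also holds for Ornstein--Uhlenbeck fields with integrable time correlations (Fannjiang and Komorowski \cite{FK02}, Komorowski and Olla \cite{KO03}). For (\ref{power}) these two situations correspond to $\alpha<0$ and to $\alpha+\beta<1$, which make up the diffusive region of the phase diagram in \cite{Fa}. Superdiffusive bounds outside this region are proved in \cite{KO02}.

Equation (\ref{ode}) itself has no ellipticity, and the diffusion must be created by $V$. Komorowski and Papanicolaou \cite{KP} proved the invariance principle for Gaussian fields with a finite range of dependence in time. Markov fields with a spectral gap were treated by Carmona and Xu \cite{CX}, Fannjiang and Komorowski \cite{FK99} and Koralov \cite{Ko}. Chojecki \cite{Ch} extended this to certain completely monotone time correlations, which arise from superpositions of Markov fields. To the best of our knowledge, the problem has remained open for general time correlations of infinite range, and for non-integrable time correlations even in the Markov case. Brownian behaviour in flows driven by persistent fractional noise has been observed numerically by Cifani and Flandoli \cite{CF}. Limit theorems such as \cite{HL,KeP} do not apply, because they require a separation of time scales in the equation.

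We solve this problem under the following hypotheses.
\begin{itemize}
\item (H1) There is $\gamma>0$ such that $\int(1+|\omega|)^\gamma(1+|k|)^n\,\dd\mu<\infty$ for all $n$.
\item (H2) $\mu$ has no atoms and $\int\varrho^{-2}\log^4(2+\varrho^{-1})\,\dd\mu<\infty$.
\item (H3) $S(\dd\omega,\dd k)\ge(1+\omega^2)^{-N}\dd\omega\,\nu(\dd k)$ for some integer $N\ge1$, where $\nu$ is the spectral measure of a stationary $\R^d$-valued field on $\R^d$ and the matrix $\nu(\R^d)$ is positive definite.
\end{itemize}
Here (H1) gives smoothness in space and H\"older continuity in time, while (H2) limits the energy of the modes which are both large and slow. The measure $\nu$ in (H3) may be arbitrarily small and may be carried by finitely many wave vectors.

\begin{theorem}\label{main}
Assume {\rm (H1)--(H3)}. There is a positive definite matrix $D$ such that, for every $T>0$, the process $(\varepsilon X_{t/\varepsilon^2})_{t\in[0,T]}$ converges in law in $C([0,T];\R^d)$, as $\varepsilon\to0$, to a Brownian motion with covariance matrix $D$. Moreover,
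\begin{equation}\label{moment}
\|X_t-X_s\|_p\le K_p|t-s|^{1/2},\qquad s,t\in\R,\quad 2\le p<\infty,
\end{equation}
and $t^{-1}\E[X_tX_t^\tp]\to D$ as $t\to\infty$.
\end{theorem}

It follows that a scalar advected by a single realization of the flow obeys a heat equation on large scales.

\begin{corollary}\label{scalar}
Assume in addition that $\nu$ has no atoms. Let $\vartheta^\varepsilon$ and $\bar\vartheta$ be the bounded solutions of
\[
\partial_t\vartheta^\varepsilon+\varepsilon^{-1}V(t/\varepsilon^2,x/\varepsilon)\cdot\nabla\vartheta^\varepsilon=0,\qquad
\partial_t\bar\vartheta=\tfrac12\dv(D\nabla\bar\vartheta)
\]
with the same initial value $\vartheta_0\in C_c^\infty(\R^d)$. Then $\int\vartheta^\varepsilon(t,x)\varphi(x)\,\dd x\to\int\bar\vartheta(t,x)\varphi(x)\,\dd x$ in $L^2(P)$ for every $t>0$ and every bounded continuous $\varphi$.
\end{corollary}

Hypothesis (H3) cannot simply be dropped: a steady shear flow $V=(w(x_2),0)$ can satisfy (H1) and (H2), and its tracer is ballistic. The integral condition in (H2) is optimal up to the power of the logarithm.

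\begin{proposition}\label{sharp}
There is a field in dimension three which satisfies {\rm (H1)}, {\rm (H3)}, and {\rm (H2)} with $\log^4$ replaced by $\log^{-2}$, such that $|X_t|/\sqrt t\to\infty$ in probability.
\end{proposition}

\begin{remark}
(1) The field (\ref{power}) satisfies (H1) and (H3). Its temporal spectral density at the wave vector $k$ is a probability density bounded by $|k|^{-2\beta}$. For $\delta>0$, the integral of $\varrho^{-2-\delta}$ against this density is therefore at most $K_\delta|k|^{-2\min\{\beta,1\}-\delta}$. Hence Theorem \ref{main} holds in the whole diffusive region $\alpha+\min\{\beta,1\}<1$, with no molecular diffusion.

(2) Let $S=s(\omega)\,\dd\omega\,\nu(\dd k)$, where $\nu$ is as in (H3) and has compact support in $\R^d\setminus\{0\}$. Then (H2) is automatic, however slowly the correlations decay in time. The choice $s(\omega)=|\omega|^{1-2H}/(1+\omega^2)$ with $H\in(\frac12,1)$ is allowed. It describes Ornstein--Uhlenbeck modes driven by fractional Brownian motions, whose correlations decay like $t^{2H-2}$.

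(3) Hypothesis (H3) excludes fields which are infinitely differentiable in time. So Theorem \ref{main} does not contain the result of \cite{KP} in full.
\end{remark}

Our starting point is the treatment of mixed noise by Pei, Inahama and Xu \cite{PIX}. They place the fractional driver in the initial $\sigma$-field and handle it path by path, while the probabilistic arguments are run, block by block in time, on an independent Brownian driver. In their system the independent noise is part of the model. In (\ref{ode}) none is given, and we extract one from $V$ itself by means of (H3). Once the rest of the field is frozen, the tracer is a Markov chain with a gradient formula, and this formula replaces molecular diffusion. No rough integration is needed, since $V$ is a function. The other main step is a multiscale construction which, under (H2), writes $V$ as a divergence plus a material derivative, up to a small error. We also use the forward--backward martingales of Lyons and Zheng \cite{LZ} and the resolvent method of \cite{KV,MW}.

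Section \ref{s2} constructs the mixed representation of $V$ and fixes notation. Section \ref{s3} contains the gradient formula and its consequences. The three results above are proved in Section \ref{s4}. The letter $K$ denotes a constant which may depend on the law of $V$ and may change at each occurrence; further dependence is shown by subscripts.

\section{Preliminaries}\label{s2}
We assume (H1)--(H3) from now on. The symbols $\nabla$ and $\dv$ refer to the space variable, and $B_R$ is the ball of radius $R$ centered at $0\in\R^d$. For a random field $F$ we set
\[
\|F\|_{n,p}=\sum_{i=0}^n\sup_{t,x}\|\nabla^iF(t,x)\|_p .
\]

\subsection{The velocity field as a mixed noise}
Since $|\omega|^{-1}$ is not integrable at $0$, (H2) and (H3) give $\nu(\{0\})=0$. Restricting $\nu$ to a large annulus, we may assume that it is supported in $\{r_*\le|k|\le1/r_*\}$ for some $r_*>0$. Then $C(x)=\int e^{\ii k\cdot x}\nu(\dd k)$ has bounded derivatives of all orders and $C(0)$ is invertible. Let $\zeta_{n,l}$, $n\in\Z$, $l\ge0$, be independent centered Gaussian fields on $\R^d$ with $\E[\zeta_{n,l}(x)\zeta_{n,l}(y)^\tp]=C(x-y)$. They are divergence free by (H3). We write $\zeta_n=(\zeta_{n,l})_{l\ge0}$.

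Fix a nonnegative $\eta\in C_c^\infty((0,1))$ with integral one. For $l\ge0$ and a constant $c>0$, put
\[
t_l=1-2^{-l},\qquad \eta_l(t)=2^{l+1}\eta(2^{l+1}(t-t_l)),\qquad c_l=c\,2^{-(N+2)l}.
\]
Thus $\eta_l$ is a probability density supported in $(t_l,t_{l+1})$. Define
\[
W(t,x)=\sum_{n\in\Z}\sum_{l\ge0}c_l\,\eta_l(t-n)\,\zeta_{n,l}(x).
\]
On the block $[n,n+1]$ this field depends only on $\zeta_n$.

We shall use the classical fact that a stationary Gaussian system whose spectral measures have no atoms is weakly mixing, hence ergodic (see \cite[Chapter 14]{CFS}). It holds for actions of $\R^d$ and $\Z\times\R^d$, because the spectral measures on the higher Wiener chaoses are absolutely continuous with respect to convolutions of atomless measures.

\begin{lemma}\label{split}
If $c$ is small, there is a centered Gaussian field $U$, independent of $(\zeta_n)_{n\in\Z}$, such that $U+W$ has the law of $V$. The field $U$ is stationary and ergodic under the shifts by $\Z\times\R^d$.
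\end{lemma}
\para{Proof:} Let $\varphi\in C_c^\infty(\R^{1+d};\R^d)$ and let $F(t)$ be the spatial Fourier transform of $\varphi(t,\cdot)$. Write $|F|_\nu^2=\int F^*\nu(\dd k)F$ and $F_l(t)=\int\eta_l(s)F(t+s)\,\dd s$. With $\langle\cdot,\cdot\rangle$ the pairing on $\R^{1+d}$, we have
\begin{align*}
\E[\langle W,\varphi\rangle^2]=\sum_lc_l^2\sum_n|F_l(n)|_\nu^2
&\le2\sum_lc_l^2\int\big(|F_l(t)|_\nu^2+|F_l'(t)|_\nu^2\big)\dd t\\
&\le K\sum_lc_l^2\int(1+\omega^2)|\hat\eta_l(\omega)|^2|\hat\varphi(\omega,\cdot)|_\nu^2\,\dd\omega .
\end{align*}
Since $(1+\omega^2)^{N+1}|\hat\eta_l(\omega)|^2\le K4^{(N+1)l}$, (H3) bounds this by $Kc^2\E[\langle V,\varphi\rangle^2]$. If $Kc^2\le1$, the covariance of $V$ minus that of $W$ is nonnegative definite. It is invariant under $\Z\times\R^d$, and we take it as the covariance of $U$. The spectral measure of $\langle U,\varphi\rangle$ for this group is dominated by that of $\langle V,\varphi\rangle$. The latter is the image of $\hat\varphi^*S\hat\varphi$ under reduction of $\omega$ modulo $2\pi$, so it has no atoms. \qed

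\medskip
We now let $\Omega$ be the canonical space of $(U,(\zeta_n)_{n\in\Z})$ and put $V=U+W$. Every linear functional of $U$ or $W$ has variance at most that of the same functional of $V$. By (H1), Kolmogorov's criterion, Fernique's theorem and the Borel--Cantelli lemma, these fields and their spatial derivatives are continuous and grow at most logarithmically. Hence $V$ generates a global flow $(\Phi_{s,t})_{s,t\in\R}$ of smooth volume-preserving diffeomorphisms. We put
\[
X_t=\Phi_{0,t}(0),\qquad J_{s,t}=\nabla\Phi_{s,t}(X_s),\qquad s,t\in\R .
\]

\subsection{The environment seen from the tracer}
For $(n,x)\in\Z\times\R^d$, let $\tau_{n,x}$ be the measure-preserving map which replaces $U$ by $U(\cdot+n,\cdot+x)$ and $\zeta_j$ by $\zeta_{j+n}(\cdot+x)$. A random variable $f$ is regarded as a field through
\[
f(n,x)=f\circ\tau_{n,x},\qquad f(x)=f(0,x).
\]
For instance, $X_t(x)=\Phi_{0,t}(x)-x$. The next lemma is well known \cite{PS}.

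\begin{lemma}\label{lagr}
For every $t\in\R$ and every random variable $f\ge0$, we have $\E[f(X_t)]=\E[f]$.
\end{lemma}
\para{Proof:} Let $Y=\Phi_{t,0}(0)$, so that $\Phi_{t,0}(y)=y+Y(y)$, and let $a$ be a probability density on $\R^d$. By stationarity and preservation of volume,
\begin{align*}
\E[f(X_t)]=\E\int a(x)f(\Phi_{0,t}(x))\,\dd x&=\E\int a(y+Y(y))f(y)\,\dd y\\
&=\int\E[a(y+Y)f]\,\dd y=\E[f].
\end{align*}
This is the claim. \qed

\medskip
In particular, $\kappa(s)=|V(s,X_s)|+|\nabla V(s,X_s)|$ has the law of $\kappa(0)$. Using Jensen's inequality for the second bound, we get
\begin{equation}\label{kappa}
\|\kappa(s)\|_p\le K\sqrt p,\qquad \Big\|\exp\int_0^1\kappa(s)\,\dd s\Big\|_p\le K_p,\qquad 1\le p<\infty .
\end{equation}
Thus $J_{s,t}$ and its inverse are bounded in every $L^p$ for $s,t\in[0,1]$. By Lemma \ref{lagr}, the invertible map $\theta=\tau_{1,X_1}$ preserves $P$. The flow property gives
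\begin{equation}\label{cocycle}
(f\circ\theta^n)(x)=f(n,\Phi_{0,n}(x)),\qquad X_t\circ\theta^n=X_{t+n}-X_n,\qquad n\in\Z .
\end{equation}

We freeze $U$ by including it in the initial $\sigma$-field of the two filtrations
\[
\G_n^+=\sigma(U,\zeta_0,\dots,\zeta_{n-1}),\qquad \G_n^-=\sigma(U,\zeta_{-1},\dots,\zeta_{-n}),\qquad n\ge0 .
\]
Write $\E_U=\E[\,\cdot\,|U]$ and $L^2_U=L^2(\sigma(U))$. The point $X_n$ is $\G_n^+$-measurable, so $\zeta_n(\cdot+X_n)$ is independent of $\G_n^+$ and has the law of $\zeta_0$. The same argument applies backward in time. Therefore, if $f$ is integrable and $\G_1^\pm$-measurable, then $f\circ\theta^{\pm n}$ is $\G_{n+1}^\pm$-measurable and
\begin{equation}\label{markov}
\E[f\circ\theta^{\pm n}\,|\,\G_n^\pm]=(\E_Uf)\circ\theta^{\pm n}.
\end{equation}
So $(U\circ\theta^n)_{n\ge0}$ is a stationary Markov chain with transition operator $\mathcal Tf=\E_U[f\circ\theta]$.

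Let $\mathcal M^\pm$ be the space of $M\in L^2(\G_1^\pm)$ with $\E_UM=0$. For $M\in\mathcal M^\pm$, the sums $\Sigma_n^\pm M=\sum_{j=0}^{n-1}M\circ\theta^{\pm j}$ form a $(\G_n^\pm)$-martingale. By orthogonality and Burkholder's inequality,
\begin{equation}\label{bdg}
\|\Sigma_n^\pm M\|_2=\sqrt n\,\|M\|_2,\qquad\|\Sigma_n^\pm M\|_p\le K_p\sqrt n\,\|M\|_p,\quad p\ge2 .
\end{equation}

The spatial averages $\Pi_Rf=|B_R|^{-1}\int_{B_R}f(x)\,\dd x$ converge in $L^2$, as $R\to\infty$, to the conditional expectation $\Pi f$ given the spatially invariant events. The $\sigma$-fields $\G_n^\pm$ are stable under spatial shifts. Hence the conditional expectations on them commute with these shifts, with $\Pi_R$ and with $\Pi$. A spatially invariant variable has a strictly invariant version, for which $f\circ\theta^{\pm1}=f\circ\tau_{\pm1,0}$. Hence $\Pi$ also commutes with composition by $\theta$.

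Finally, let $\nabla$ also denote the generator of the spatial shifts in $L^{3/2}(P)$, and let $\mathbb D$ be its domain. This operator is closed, commutes with $\E_U$, and satisfies $\E[\nabla f]=0$. It agrees with the pathwise gradient on $C^1$ fields which lie in $L^{3/2}$ together with their gradient. We call $\int a(x)f(x)\,\dd x$ a \emph{test variable} if $a\in C_c^\infty(\R^d)$ and $f$ is bounded and $\sigma(U)$-measurable. Test variables are dense in $L^2_U$ and, for the graph norm, in the $\sigma(U)$-measurable part of $\mathbb D$.

\section{Flows driven by the mixed noise}\label{s3}
The next proposition is a formula of Bismut type \cite{Bi}. We cancel a variation of the starting point by successive adapted shifts of $\zeta_{0,0},\zeta_{0,1},\dots$, each of which leaves a smaller residual. This use of residuals is in the spirit of Hairer and Mattingly \cite{HM}.

\begin{proposition}\label{bismut}
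There is a $\G_1^+$-measurable random vector $\xi$, with moments of all orders and $\E_U\xi=0$, which has the following property. For $v\in\R^d$ and $f\in L^2_U$, the variable $\E_U[v\cdot X_1+f\circ\theta]$ belongs to $\mathbb D$ and
\begin{equation}\label{grad}
v+\nabla\E_U[v\cdot X_1+f\circ\theta]=\E_U[(v\cdot X_1+f\circ\theta)\,\xi].
\end{equation}
\end{proposition}
\para{Proof:} Fix $u\in\R^d$. Put $r_0=u$ and define recursively
\[
h_l(x)=C(x-X_{t_l})C(0)^{-1}r_l,\qquad
r_{l+1}=J_{t_l,t_{l+1}}r_l-\int\eta_l(s)J_{s,t_{l+1}}h_l(X_s)\,\dd s .
\]
Both $r_l$ and $X_{t_l}$ are functions of $U$ and $\zeta_{0,i}$, $i<l$. Let $\kappa_l=\int_{t_l}^{t_{l+1}}\kappa(s)\,\dd s$. For $s\in[t_l,t_{l+1}]$ we have $|J_{s,t_{l+1}}-I_d|\le\kappa_le^{\kappa_l}$ and $|h_l(X_s)-r_l|\le K\kappa_l|r_l|$. Since $\eta_l$ is a probability density, it follows that $|r_{l+1}|\le K\kappa_le^{\kappa_l}|r_l|$. H\"older's inequality and (\ref{kappa}) give, for $l\ge1$,
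\begin{equation}\label{resid}
\|r_l\|_p\le K_pK^l|u|\prod_{i<l}\|\kappa_i\|_{2pl}\le K_p\big(K\sqrt{pl}\big)^l\,2^{-l^2/2}|u| .
\end{equation}
Set $\xi_l=c_l^{-1}\zeta_{0,l}(X_{t_l})\cdot C(0)^{-1}r_l$. Given $U$ and $\zeta_{0,i}$, $i\ne l$, this variable is centered Gaussian with variance at most $Kc_l^{-2}|r_l|^2$. The numbers $c_l^{-1}$ grow only exponentially, so $\sum_l\xi_l$ converges in every $L^p$ by (\ref{resid}). The sum is linear in $u$, and we write it as $\xi\cdot u$. Clearly $\E_U\xi=0$.

Let $f$ be a test variable and $F(y)=v\cdot y+f(1,y)$. This function is smooth, has a bounded gradient and depends only on $U$. Condition again on $U$ and $\zeta_{0,i}$, $i\ne l$. The conditional covariance of $\zeta_{0,l}(x)$ and $\xi_l$ is $c_l^{-1}h_l(x)$. Shifting $\zeta_{0,l}$ in the direction $c_l^{-1}h_l$ shifts $V$ in the direction $\eta_l(t)h_l(x)$, and the corresponding derivative of $X_1$ is
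\[
\int\eta_l(s)J_{s,1}h_l(X_s)\,\dd s=J_{t_l,1}r_l-J_{t_{l+1},1}r_{l+1}.
\]
One-dimensional Gaussian integration by parts therefore yields
\[
\E_U\big[\nabla F(X_1)\cdot(J_{t_l,1}r_l-J_{t_{l+1},1}r_{l+1})\big]=\E_U[F(X_1)\xi_l].
\]
Summing over $l$ and using (\ref{resid}), we obtain $\E_U[\nabla F(X_1)\cdot J_{0,1}u]=\E_U[F(X_1)\,\xi\cdot u]$. The field associated with $v\cdot X_1+f\circ\theta$ is $F(\Phi_{0,1}(x))-v\cdot x$, so this is (\ref{grad}). The right side of (\ref{grad}) is continuous as a map from $f\in L^2_U$ to $L^{3/2}$. As $\nabla$ is closed, the formula extends to all $f\in L^2_U$. \qed

\begin{lemma}\label{ergodic}
The Markov chain $(U\circ\theta^n)_{n\ge0}$ is ergodic.
\end{lemma}
\para{Proof:} Let $f\in L^2_U$ and $\mathcal Tf=f$. Then $\|f\circ\theta-f\|_2^2=2\E[f(f-\mathcal Tf)]=0$. By (\ref{grad}) with $v=0$, we get $\nabla f=f\,\E_U\xi=0$. So $f$ is spatially invariant, and $f=f\circ\theta=f\circ\tau_{1,0}$. By Lemma \ref{split}, $f$ is constant. \qed

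\medskip
Call a random vector field $\Psi$ \emph{admissible} if $\Psi$ and $\nabla\Psi$ are continuous, $\|\Psi\|_{1,p}<\infty$ for all finite $p$, $\Psi(t+n,x+y)=\Psi(t,x)\circ\tau_{n,y}$, and $\Psi(t,0)$ is $\G_1^+$-measurable for $t\in[0,1]$. The integral of the divergence of such a field along the trajectory splits into a forward and a backward martingale.

\begin{proposition}\label{fb}
For every admissible $\Psi$ there are $M^\pm[\Psi]\in\mathcal M^\pm$, linear in $\Psi$, such that $\Pi M^\pm[\Psi]=0$, $\|M^\pm[\Psi]\|_p\le K_p\|\Psi\|_{1,2p}$ for $p\ge2$, and
\begin{equation}\label{fbeq}
\int_0^n\dv\Psi(s,X_s)\,\dd s=\Sigma_n^+M^+[\Psi]+(\Sigma_n^-M^-[\Psi])\circ\theta^n,\qquad n\ge1 .
\end{equation}
\end{proposition}
\para{Proof:} Put
\[
Z=\int_0^1\dv\Psi(s,X_s)\,\dd s,\qquad\psi=\E_U\int_0^1J_{0,s}^{-1}\Psi(s,X_s)\,\dd s,\qquad Q=\E_UZ+\xi\cdot\psi .
\]
Lemma \ref{lagr} and H\"older's inequality give $\|Z\|_p+\|Q\|_p\le K_p\|\Psi\|_{1,2p}$. For a test variable $g$ and $s\in[0,1]$, consider the spatially stationary field $\tilde g(y)=g(\Phi_{s,0}(y))$. It satisfies $\tilde g(X_s)=g$. Applying Lemma \ref{lagr} twice, we find
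\begin{align*}
\E[g\dv\Psi(s,X_s)]=\E[\tilde g(0)\dv\Psi(s,0)]&=-\E[\nabla\tilde g(0)\cdot\Psi(s,0)]\\
&=-\E[\nabla g\cdot J_{0,s}^{-1}\Psi(s,X_s)].
\end{align*}
Thus $\E[gZ]=-\E[\nabla g\cdot\psi]$, and this extends to all $\sigma(U)$-measurable $g\in\mathbb D$. The same computation with any bounded spatially invariant $g$ shows that $\Pi Z=0$.

For $f\in L^2_U$, take $g=\mathcal Tf$ and use (\ref{grad}) with $v=0$:
\[
\E[(f\circ\theta)Q]=\E[(\mathcal Tf)Z]+\E[\nabla\mathcal Tf\cdot\psi]=0 .
\]
This says that $\E_U[Q\circ\theta^{-1}]=0$. Since $\theta^{-1}=\tau_{-1,X_{-1}}$, the variable $Q\circ\theta^{-1}$ is $\G_1^-$-measurable, so it belongs to $\mathcal M^-$. Also $Z-Q\in\mathcal M^+$, because $\E_U\xi=0$. Define
\[
M^+[\Psi]=(1-\Pi)(Z-Q),\qquad M^-[\Psi]=(1-\Pi)(Q\circ\theta^{-1}).
\]
The projection $\Pi$ preserves $\mathcal M^\pm$, and $\Pi Z=0$ gives $Z=M^+[\Psi]+M^-[\Psi]\circ\theta$. Composing with $\theta^j$ and summing over $0\le j<n$ proves (\ref{fbeq}). \qed

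\section{Invariance principle}\label{s4}
Under (H2) the field $V$ need not be the divergence of a stationary field. We first show that it is one up to terms whose contribution to $X_n$ is $o(\sqrt n)$. This gives (\ref{moment}) and shows that distant tracers have no common displacement of order $\sqrt n$. These two facts then allow us to approximate $X_n$ by a single martingale. A unit vector $v\in\R^d$ is fixed throughout.

\subsection{Some estimates on the velocity field}
Choose an even Schwartz function $\phi$ on $\R^d$ such that $\hat\phi=1$ near $0$ and $\hat\phi$ is supported in $\{|k|<r_*\}$. Put $V^\flat=\phi*V$ and $V^\sharp=V-V^\flat$, with convolution in space. Since $\phi*W=0$, the field $V^\flat$ is $\sigma(U)$-measurable. The antisymmetric matrix
\[
\Gamma_{ab}=\Delta^{-1}(\partial_aV_b^\sharp-\partial_bV_a^\sharp)
\]
is, at each time $t$, a spatial convolution of $V(t,\cdot)$ with an integrable, rapidly decreasing kernel. It satisfies $\sum_a\partial_a\Gamma_{ab}=V^\sharp_b$. Hence, for every smooth function $G$,
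\begin{equation}\label{stream}
V^\sharp\cdot\nabla G=\dv(\Gamma\nabla G).
\end{equation}

For $V^\flat$ we use a parabolic Littlewood--Paley decomposition, and we split products by frequency as in Bony's calculus \cite{Bo}. Let $\mathcal P$ be the smallest algebra of scalar fields which contains the components of $V^\flat$ and is closed under spatial differentiation and under space-time convolution with signed measures having all moments. Its elements are $\sigma(U)$-measurable, stationary, continuous, smooth in space and of at most polynomial growth. All their norms $\|\cdot\|_{n,p}$, $p<\infty$, are finite. The \emph{spectrum} of such a field means the support of its pathwise Fourier transform.

Let $\chi$ be an even Schwartz function on $\R^{1+d}$ with $\hat\chi=1$ on $\{\varrho\le1\}$ and $\hat\chi=0$ on $\{\varrho\ge2\}$. For $j\ge0$ let $\mathsf L_j$ be the convolution with symbol $\hat\chi(4^j\omega,2^jk)$, and let $\mathsf L_j$ be the identity for $j<0$. For $j\ge0$ and $F\in\mathcal P$ we can write
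\begin{equation}\label{bern}
(\mathsf L_{j-1}-\mathsf L_j)F=4^j\partial_t\mathsf A_jF+2^j\dv\mathsf B_jF,
\end{equation}
where $\mathsf A_j$ and $\mathsf B_j$ are convolutions with measures of uniformly bounded total variation, and $\mathsf A_jF$ is $C^1$ in $(t,x)$. For $j=0$, this follows by integrating the identity
\[
F(t,x)-F(t-t',x-x')=\partial_t\int_0^{t'}F(t-s,x)\,\dd s+\dv\int_0^1x'F(t-t',x-sx')\,\dd s
\]
against $\chi(t',x')$. For $j\ge1$, let $\mathsf A_j$ and $\mathsf B_j$ have the symbols
\[
\frac{-\ii\omega\,\sigma(\omega,k)}{\omega^2+|k|^2}\quad\text{and}\quad\frac{-\ii k\,\sigma(\omega,k)}{\omega^2+|k|^2},\qquad\text{where }\sigma(\omega,k)=\hat\chi(\omega/4,k/2)-\hat\chi(\omega,k),
\]
evaluated at $(4^j\omega,2^jk)$. In this case $\mathsf A_jF$ has spectrum in $\{\varrho\le2^{2-j}\}$ and
\begin{equation}\label{bern2}
\|\nabla\mathsf A_jF\|_{2,p}\le K2^{-j}\|F\|_{2,p},\qquad j\ge1 .
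\end{equation}

The fields $V_j=(\mathsf L_{j-1}-\mathsf L_j)V^\flat$, $j\ge0$, are divergence free and have spectrum in $\{\varrho\ge2^{-j}\}$. Put $b_0=1$ and $b_j=2^j\mu(\varrho\le2^{2-j})^{1/2}$ for $j\ge1$. By (H2), $\sum_jj^4b_j^2<\infty$. The Cauchy--Schwarz inequality and the growth of Gaussian moments give
\begin{equation}\label{bj}
\sum_{j\ge0}(j+1)b_j<\infty,\qquad\|V_j\|_{2,p}+\|\mathsf L_jV^\flat\|_{2,p}\le K\sqrt p\,2^{-j}b_j .
\end{equation}
The next lemma replaces $\partial_t$ in (\ref{bern}) by the material derivative $\mathcal D=\partial_t+V^\flat\cdot\nabla$, with no loss in the powers of $2^j$.

\begin{lemma}\label{multi}
There are linear maps $G_j:\mathcal P\to\mathcal P$ and $\Psi_j:\mathcal P\to\mathcal P^d$, $j\ge0$, such that $G_j[F]$ is $C^1$ in $(t,x)$,
\begin{equation}\label{dec}
F-\mathsf L_jF=\mathcal DG_j[F]+\dv\Psi_j[F],
\end{equation}
and, for all $p\ge2$,
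\begin{equation}\label{decb}
\|\Psi_j[F]\|_{1,p}+\|\nabla G_j[F]\|_{1,p}+2^{-j}\|G_j[F]\|_{0,p}\le K_p2^j\|F\|_{2,4p}.
\end{equation}
\end{lemma}
\para{Proof:} We use induction on $j$, starting from $G_{-1}=0$ and $\Psi_{-1}=0$. Let $a=4^j\mathsf A_jF$, and let $F_i=V_i\cdot\nabla a$ for $0\le i\le j-4$. Since $V^\flat=\mathsf L_{j-4}V^\flat+\sum_{i=0}^{j-4}V_i$, (\ref{bern}) becomes
\[
(\mathsf L_{j-1}-\mathsf L_j)F=\mathcal Da+\dv\big(2^j\mathsf B_jF-a\,\mathsf L_{j-4}V^\flat\big)-\sum_{i=0}^{j-4}F_i .
\]
By the triangle inequality for $\varrho$, on the spectrum of $F_i$ we have $\varrho\ge2^{-i}-2^{2-j}\ge\frac34\,2^{-i}$. Thus $\mathsf L_{i+2}F_i=0$, and we can apply (\ref{dec}) to $F_i$ at the earlier level $i+2$. So (\ref{dec}) holds at level $j$ with
\begin{align*}
G_j[F]&=G_{j-1}[F]+a-\sum_{i=0}^{j-4}G_{i+2}[F_i],\\
\Psi_j[F]&=\Psi_{j-1}[F]+2^j\mathsf B_jF-a\,\mathsf L_{j-4}V^\flat-\sum_{i=0}^{j-4}\Psi_{i+2}[F_i].
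\end{align*}

Each product with $V_i$ costs some integrability, and we arrange these losses to be summable. Fix $p$ and define $p_j\in[2p,4p)$ by
\[
\frac1{p_j}=\frac1{4p}\Big(1+\frac1{j+1}\Big).
\]
Let $y_j$ be the least constant such that the left side of (\ref{decb}) is at most $y_j2^j\|F\|_{2,p_j}$ for all $F\in\mathcal P$, and let $y_{-1}=0$. As $p_j$ increases, the terms of level $j-1$ contribute at most $y_{j-1}/2$ to $y_j$. By (\ref{bern2}) for $j\ge1$, and trivially for $j=0$, we have $\|\nabla a\|_{1,p}\le K2^j\|F\|_{2,p}$. Moreover,
\[
\|a\|_{1,2p}\le K4^j\|F\|_{2,2p},\qquad\|\mathsf L_{j-4}V^\flat\|_{1,2p}\le K_p2^{-j}.
\]
Hence the terms $a$, $2^j\mathsf B_jF$ and $a\,\mathsf L_{j-4}V^\flat$ contribute at most $K_p$. Finally, let $q_i=4p(i+3)(i+4)$, so that $1/p_{i+2}=1/q_i+1/p_{i+3}$. By (\ref{bern2}) and (\ref{bj}),
\[
2^{i+2}\|F_i\|_{2,p_{i+2}}\le K2^i\|V_i\|_{2,q_i}\|\nabla a\|_{2,p_{i+3}}\le K_p(i+1)b_i\,2^j\|F\|_{2,p_j}.
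\]
Altogether,
\[
y_j\le\tfrac12y_{j-1}+K_p+K_p\sum_{i=0}^{j-4}(i+1)b_i\,y_{i+2}.
\]
All $y_j$ are therefore finite, and $\bar y_j=\max_{i\le j}y_i$ satisfies
\[
\bar y_j\le2K_p+2K_p\sum_{i=0}^{j-4}(i+1)b_i\,\bar y_{i+2}.
\]
By (\ref{bj}) and the discrete Gronwall lemma, $\sup_j\bar y_j<\infty$. This proves (\ref{decb}). \qed

\subsection{Some estimates on the displacement and its spatial averages}
\begin{proposition}\label{two}
There are $M^\pm\in\mathcal M^\pm$, with moments of all orders and $\Pi M^\pm=0$, such that for every $p\ge2$
\begin{equation}\label{twoeq}
\big\|v\cdot X_n-\Sigma_n^+M^+-(\Sigma_n^-M^-)\circ\theta^n\big\|_p=o(\sqrt n).
\end{equation}
Consequently, (\ref{moment}) holds and $\|\Pi X_n\|_2=o(\sqrt n)$.
\end{proposition}
\para{Proof:} For $\ell\ge0$ put
\[
G^\ell=\sum_{j=0}^\ell G_{j+2}[v\cdot V_j],\qquad\Psi^\ell=\Gamma(v-\nabla G^\ell)+\sum_{j=0}^\ell\Psi_{j+2}[v\cdot V_j].
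\]
Since $\mathsf L_{j+2}V_j=0$, (\ref{dec}) and (\ref{stream}) give
\begin{equation}\label{Vdec}
v\cdot V=(\partial_t+V\cdot\nabla)G^\ell+\dv\Psi^\ell+v\cdot\mathsf L_\ell V^\flat .
\end{equation}
The field $\Psi^\ell$ is admissible, because $\Gamma(t,\cdot)$ depends only on $V(t,\cdot)$ and the other terms depend only on $U$. By (\ref{decb}) and (\ref{bj}), the sequence $(\Psi^\ell)$ is Cauchy for every norm $\|\cdot\|_{1,p}$, and
\[
\|G^\ell\|_{0,p}\le K_p\sum_{j\le\ell}2^jb_j=o(2^\ell),\qquad\|\mathsf L_\ell V^\flat\|_{0,p}=o(2^{-\ell}).
\]
By Proposition \ref{fb}, $M^\pm[\Psi^\ell]$ converges in every $L^p$ to some $M^\pm\in\mathcal M^\pm$ with $\Pi M^\pm=0$.

Given $n$, choose $\ell$ with $4^\ell\le n<4^{\ell+1}$ and integrate (\ref{Vdec}) along the trajectory. The first term on the right gives $G^\ell(n,X_n)-G^\ell(0,0)$. By Lemma \ref{lagr}, (\ref{fbeq}) and (\ref{bdg}), the left side of (\ref{twoeq}) is at most
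\[
2\|G^\ell\|_{0,p}+n\|\mathsf L_\ell V^\flat\|_{0,p}+K_p\sqrt n\sum_\pm\|M^\pm[\Psi^\ell]-M^\pm\|_p=o(\sqrt n).
\]
Since $v$ is arbitrary, we get $\|X_n\|_p\le K_p\sqrt n$ and $\|\Pi X_n\|_2=o(\sqrt n)$. Together with (\ref{cocycle}) and the bound $\|X_t-X_s\|_p\le K_p|t-s|$ from (\ref{kappa}), the first estimate yields (\ref{moment}). \qed

\medskip
On scales much larger than the displacement, spatial averaging almost commutes with the dynamics.

\begin{lemma}\label{comm}
For $F\in L^4$, $j\in\Z$ and $R>0$,
\[
\|\Pi_R(F\circ\theta^j)-(\Pi_RF)\circ\theta^j\|_2\le K\big(|j|^{1/2}/R\big)^{1/4}\|F\|_4 .
\]
\end{lemma}
\para{Proof:} By (\ref{cocycle}), the two terms are the averages of $F(j,\cdot)$ over $\Phi_{0,j}(B_R)$ and over $X_j+B_R$. Both sets have volume $|B_R|$, so their two set differences have the same volume, say $\delta|B_R|$ with $\delta\in[0,1]$. By the Cauchy--Schwarz inequality, the averages differ by at most
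\[
\delta^{1/2}\big(\Pi_R(F^2\circ\theta^j)\big)^{1/2}+\delta^{1/2}\big((\Pi_RF^2)\circ\theta^j\big)^{1/2}.
\]
The $L^2$ norm of this expression is at most $2(\E\delta)^{1/4}\|F\|_4$. If $x\in B_R$ and $\Phi_{0,j}(x)\notin X_j+B_R$, then $|X_j(x)|+|X_j|\ge R-|x|$. Hence
\[
\E\delta\le\frac2{|B_R|}\int_{B_R}P(2|X_j|\ge R-|x|)\,\dd x\le\frac{K\,\E|X_j|}R,
\]
and (\ref{moment}) completes the proof. \qed

\medskip
We say that a sequence $(F_n)$ in $L^2$ \emph{averages out} if
\[
\lim_{A\to\infty}\limsup_{n\to\infty}n^{-1/2}\|\Pi_{A\sqrt n}F_n\|_2=0 .
\]

\begin{lemma}\label{sweep}
If $M\in\mathcal M^\pm$ and $\Pi M=0$, then $(\Sigma_n^\pm M)$ averages out. So does $(v\cdot X_n)$.
\end{lemma}
\para{Proof:} Let $R=A\sqrt n$. Since $\Pi_R$ commutes with conditioning on $\G_j^\pm$, the variables $\Pi_R(M\circ\theta^{\pm j})$, $j\ge0$, are martingale differences and thus orthogonal. For $j\le n$ and any $F\in L^4$, Lemma \ref{comm} gives
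\[
\|\Pi_R(M\circ\theta^{\pm j})\|_2\le\|\Pi_RM\|_2+2\|M-F\|_2+KA^{-1/4}\|F\|_4 .
\]
The right side therefore also bounds $n^{-1/2}\|\Pi_R\Sigma_n^\pm M\|_2$. The first claim follows on letting $n\to\infty$, then $A\to\infty$, and then $F\to M$ in $L^2$.

For $M^-$ from Proposition \ref{two} we have $\|\Sigma_n^-M^-\|_4\le K\sqrt n$. Lemma \ref{comm} with $F=\Sigma_n^-M^-$ and $j=n$ shows that $((\Sigma_n^-M^-)\circ\theta^n)$ averages out as well. The second claim now follows from (\ref{twoeq}). \qed

\medskip
We next construct the martingale increment and approximate correctors.

\begin{lemma}\label{corr}
There are $m\in\mathcal M^+$ and a sequence $(g_i)$ in $L^2_U$ such that $\Pi m=0$, $\E[m\xi]=v$,
\begin{equation}\label{cob}
g_i-g_i\circ\theta\to v\cdot X_1-m\quad\text{in }L^2,
\end{equation}
and $\Lambda(r):=\sup_i\sup_{|x|\le r}\|g_i(x)-g_i\|_1=o(r)$ as $r\to\infty$.
\end{lemma}
\para{Proof:} Let $z_j=\E_U[v\cdot X_j]$. By (\ref{markov}), $z_j=\sum_{i<j}\mathcal T^iz_1$, so $z_{j+1}=z_1+\mathcal Tz_j$. For $\lambda=1/n$ define
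\[
f_\lambda=\sum_{j\ge0}\lambda(1+\lambda)^{-j-1}z_j,\qquad m_\lambda=v\cdot X_1+f_\lambda\circ\theta-(1+\lambda)f_\lambda .
\]
Then $(1+\lambda)f_\lambda=z_1+\mathcal Tf_\lambda$, and hence $m_\lambda\in\mathcal M^+$. Proposition \ref{two} gives $\|f_\lambda\|_2\le K\sqrt n$ and $\|\Pi f_\lambda\|_2=o(\sqrt n)$. We have
\[
\Sigma_n^+m_\lambda=v\cdot X_n+f_\lambda\circ\theta^n-f_\lambda-\lambda\sum_{j=0}^{n-1}f_\lambda\circ\theta^j .
\]
Taking $L^2$ norms in this identity and in its image under $\Pi$, and using (\ref{bdg}), we obtain $\|m_\lambda\|_2\le K$ and $\|\Pi m_\lambda\|_2\to0$. By Proposition \ref{bismut}, $f_\lambda\in\mathbb D$ and
\begin{equation}\label{gradf}
v+(1+\lambda)\nabla f_\lambda=\E_U[m_\lambda\xi].
\end{equation}
In particular, $\nabla f_\lambda$ is bounded in $L^{3/2}$ and $\E[m_\lambda\xi]=v$.

Let $m$ be a weak limit point of $m_\lambda$ in $L^2$ as $\lambda\to0$. Then $m\in\mathcal M^+$, $\Pi m=0$ and $\E[m\xi]=v$. By Mazur's lemma, there are finite convex combinations of $\{m_\lambda:\lambda\le1/i\}$ which converge strongly to $m$ as $i\to\infty$. Let $g_i$ be the same combinations of the $f_\lambda$. Since $\lambda f_\lambda\to0$ in $L^2$, (\ref{cob}) holds. By (\ref{gradf}), $\nabla g_i\to\E_U[m\xi]-v$ in $L^{3/2}$. For every $i_0$,
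\[
\Lambda(r)\le r\sup_{i\ge i_0}\|\nabla g_i-\nabla g_{i_0}\|_1+2\max_{i\le i_0}\|g_i\|_1,
\]
which shows that $\Lambda(r)=o(r)$. \qed

\subsection{Proof of Theorem \ref{main}}
Put $\mathcal R_n=v\cdot X_n-\Sigma_n^+m$. Then $\|\mathcal R_n\|_2\le K\sqrt n$, and $(\mathcal R_n)$ averages out by Lemma \ref{sweep}. We show that $\mathcal R_n$ is close to its spatial average.

Let $R=A\sqrt n$ and, for $x\in B_R$, let $E_x=\{|X_n|\le R,\ |X_n(x)|\le R\}$. By (\ref{moment}), $P(E_x^c)\le KA^{-2}$. By (\ref{cob}), $\mathcal R_n$ is the $L^2$ limit of $\mathcal R_n^i=g_i-g_i\circ\theta^n$ as $i\to\infty$. By (\ref{cocycle}),
\[
\mathcal R_n^i(x)-\mathcal R_n^i=\big(g_i(x)-g_i\big)-\big(g_i(n,\Phi_{0,n}(x))-g_i(n,X_n)\big).
\]
The change of variables $y=\Phi_{0,n}(x)-X_n$ preserves volume, and $y\in B_{3R}$ on $E_x$. Therefore
\begin{equation}\label{change}
\int_{B_R}\mathbf 1_{E_x}\big|g_i(n,\Phi_{0,n}(x))-g_i(n,X_n)\big|\,\dd x\le\int_{B_{3R}}|g_i(y)-g_i|\circ\theta^n\,\dd y .
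\end{equation}
Taking expectations and letting $i\to\infty$, we get
\[
\frac1{|B_R|}\int_{B_R}\E\big[\mathbf 1_{E_x}|\mathcal R_n(x)-\mathcal R_n|\big]\,\dd x\le(1+3^d)\Lambda(3R).
\]
On $E_x^c$ we use the Cauchy--Schwarz inequality. The result is
\[
\|\mathcal R_n\|_1\le\|\Pi_{A\sqrt n}\mathcal R_n\|_2+(1+3^d)\Lambda(3A\sqrt n)+KA^{-1}\sqrt n .
\]
Divide by $\sqrt n$, let $n\to\infty$ and then $A\to\infty$. This shows that $\|\mathcal R_n\|_1=o(\sqrt n)$.

Letting $v$ run through the standard basis, we obtain a random vector $\mathbf m$ with components in $\mathcal M^+$ such that
\begin{equation}\label{approx}
\|X_n-\Sigma_n^+\mathbf m\|_1=o(\sqrt n),\qquad\E[\xi\,\mathbf m^\tp]=I_d .
\end{equation}
Set $D=\E[\mathbf m\mathbf m^\tp]$. For $u\in\R^d$ we have $|u|=|\E[\xi\,(\mathbf m\cdot u)]|\le\|\xi\|_2\,(u\cdot Du)^{1/2}$, so $D$ is positive definite.

By (\ref{markov}), the predictable bracket of $\Sigma_n^+\mathbf m$ is $\sum_{j<n}\E_U[\mathbf m\mathbf m^\tp]\circ\theta^j$. Divided by $n$, it converges to $D$ in $L^1$, by Lemma \ref{ergodic} and the ergodic theorem. The Lindeberg condition holds because the increments are identically distributed and square integrable. The martingale central limit theorem \cite{HH} and (\ref{approx}) show that the finite-dimensional distributions of $\varepsilon X_{\cdot/\varepsilon^2}$ converge to those of the Brownian motion with covariance matrix $D$. Finally, (\ref{moment}) with $p=4$ gives tightness by Kolmogorov's criterion, as well as the uniform integrability of $|X_t|^2/t$. This proves the theorem. \qed

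\subsection{Proofs of Corollary \ref{scalar} and Proposition \ref{sharp}}
\para{Proof of Corollary \ref{scalar}:} Since the flow preserves volume,
\[
\int\vartheta^\varepsilon(t,x)\varphi(x)\,\dd x=\int\vartheta_0(x)\,\varphi\big(x+\varepsilon X_{t/\varepsilon^2}(x/\varepsilon)\big)\,\dd x .
\]
By Theorem \ref{main}, the mean has the required limit. It remains to show that the variance tends to zero. Let $n=\lfloor t/\varepsilon^2\rfloor$. By (\ref{approx}), stationarity and dominated convergence, it suffices to prove the following: every sequence $\varepsilon\to0$ has a subsequence along which, for almost every $z$, the pair $\varepsilon\Sigma_n^+\mathbf m$, $\varepsilon(\Sigma_n^+\mathbf m)(z/\varepsilon)$ converges in law to two independent Gaussian vectors.

The mutual bracket of this pair is $\varepsilon^2\sum_{j<n}q_j(z/\varepsilon)$, where
\[
q_j(x)=\E\big[(\mathbf m\circ\theta^j)\,\big((\mathbf m\circ\theta^j)(x)\big)^\tp\,\big|\,\G_j^+\big].
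\]
By the martingale central limit theorem, we only need to show that, for every $L>0$ and with $R=L/\varepsilon$,
\begin{equation}\label{cross}
\max_{j<n}\frac1{|B_R|}\int_{B_R}\E|q_j(x)|\,\dd x\to0 .
\end{equation}
Since $\nu$ has no atoms, $\zeta_0$ is weakly mixing under spatial shifts. Approximating $\mathbf m$ in $L^2$ by finite sums of products $f(U)g(\zeta_0)$ with $\E g(\zeta_0)=0$, we see that the term $j=0$ in (\ref{cross}) tends to zero.

As in (\ref{markov}), $q_j(x)$ is the value of $q_0(y)\circ\theta^j$ at $y=\Phi_{0,j}(x)-X_j$. With $\Xi=\E_U|\mathbf m|^2$, we also have $2|q_j(x)|\le\Xi\circ\theta^j+(\Xi\circ\theta^j)(x)$. For $A\ge1$, change variables as in (\ref{change}) on the event $\{|X_j|\le AR,\ |X_j(x)|\le AR\}$. This bounds the left side of (\ref{cross}) by
\[
\frac{(3A)^d}{|B_{3AR}|}\int_{B_{3AR}}\E|q_0(y)|\,\dd y+\sup\big\{\E[\Xi\,\mathbf 1_E]:P(E)\le K_{t,L}A^{-2}\big\}.
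\]
Letting $\varepsilon\to0$ and then $A\to\infty$ proves (\ref{cross}). \qed

\para{Proof of Proposition \ref{sharp}:} Let $V'$ be a planar field satisfying (H1)--(H3), and let $Y$ be its tracer. Let $w$ be an independent centered Gaussian scalar field on $\R\times\R^2$ with covariance
\[
\frac1{1+|t|+|y|^2}=\int_0^\infty e^{-\lambda}e^{-\lambda|t|}e^{-\lambda|y|^2}\,\dd\lambda .
\]
The field $V(t,y,x_3)=(V'(t,y),w(t,y))$ on $\R\times\R^3$ is divergence free. The spectral measure $\mu_w$ of $w$ is the mixture, with weight $e^{-\lambda}\dd\lambda$, of the products of a Cauchy law of scale $\lambda$ and a planar Gaussian law of covariance $2\lambda I_2$. So (H1) holds for $V$, and the part $\lambda\in[1,2]$ of the mixture gives (H3). Moreover, $\mu_w$ has no atoms and
\[
\mu_w(\varrho\le r)\le\int_0^\infty\min\{1,r^2/\lambda\}^2\,\dd\lambda=2r^2 .
\]
Summing over dyadic values of $r$ gives (H2) with $\log^{-2}$ in place of $\log^4$.

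Given $V'$, the third coordinate of $X_t$ is centered Gaussian with variance
\[
\sigma_t^2=\int_0^t\!\!\int_0^t\frac{\dd s\,\dd s'}{1+|s-s'|+|Y_s-Y_{s'}|^2}.
\]
Let $a_t=\int_0^t\int_0^t(1+|s-s'|)^{-1}\dd s\,\dd s'$, so that $a_t\sim2t\log t$. By the Cauchy--Schwarz inequality and (\ref{moment}) applied to $Y$,
\[
a_t^2\,\E[\sigma_t^{-2}]\le\int_0^t\!\!\int_0^t\frac{1+|s-s'|+\E|Y_s-Y_{s'}|^2}{(1+|s-s'|)^2}\,\dd s\,\dd s'\le Ka_t .
\]
Hence, for every $A>0$,
\[
P(|X_t|\le A\sqrt t)\le A\sqrt t\;\E[\sigma_t^{-1}]\le KA(\log t)^{-1/2}\to0 ,
\]
which proves the proposition. \qed

\end{document}
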